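\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\begin{document}

\title[Wave Operators for Square Integrable Perturbations]{Wave Operators for
Schr\"odinger Operators with Square Integrable Perturbations}
\author{Claude}
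\date{Autonomous unpublished manuscript}


\begin{abstract}
We settle the existence problem for modified wave operators of one-dimensional
Schr\"odinger operators with square integrable potentials. The wave operators of Christ and
Kiselev, which exist for potentials in $L^p$ with $p<2$, can fail to exist for $p=2$, and we
find the logarithmic threshold at which this happens. With another phase, read off from the
Weyl solution, the wave operators exist and are complete for every $L^2$ perturbation of a
constant, periodic, or finite-gap background, including the steplike case.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with time-dependent scattering theory for one-dimensional Schr\"odinger
operators whose potential differs from a constant, periodic, or finite-gap background by a
square integrable function $V$.

For $V\in L^1$ the wave operators exist and are complete by trace class theory. For smooth
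long-range potentials the free evolution has to be corrected by a phase, as was found by
Dollard \cite{dol} and by Buslaev and Matveev \cite{bm}. Without smoothness the natural limit
of the theory is $L^2$. Deift and Killip \cite{dk} proved that such potentials preserve the
absolutely continuous spectrum, and Killip \cite{kil} extended this to periodic backgrounds,
whereas potentials in $L^p$ with $p>2$ can destroy it \cite{kls}. Christ and Kiselev \cite{ck}
showed for $H_0=-d^2/dx^2$, $H=H_0+V$ on the half-line and $V\in L^1+L^p$, $p<2$, that the
strong limit
\be\label{CK}
\lim_{t\to+\infty}\E^{\I tH}\E^{-\I tH_0+\I\Phi_1(H_0,t)},\qquad
\Phi_1(\la,t)=-\frac1{2\sqrt\la}\int_0^{2\sqrt\la\,t}V(x)\,dx,
\ee
exists and is complete, that is, its range is the absolutely continuous subspace of $H$.
The case $p=2$ was left open; see also the survey \cite{dks}. For Dirac operators it was solved
by Denisov \cite{d04}, with extensions to the Szeg\H{o} class in \cite{bes}, \cite{bd}. In those
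models all energies travel at the same speed. For dispersive models the closest results known
to us are the weak asymptotics in \cite{d10} and the theorem of Denisov and Young \cite{dy}
on Jacobi matrices of Szeg\H{o} class, which needs an additional decay assumption.

We show that the answer for $p=2$ is negative. There is a smooth $V\in L^2$ with
$V(x)=O((x\log x)^{-1/2})$ for which the limit \eqref{CK} exists on no nonzero vector, not
even weakly (Theorem~\ref{thm:counter}). Only the phase is at fault. If $\Phi_1$ is replaced
by the relative argument of the Weyl solutions at the complex energy $\la+\I t^{-1/2}$, then the
wave operators exist and are complete for \emph{every} $V\in L^2$, and this remains true on
periodic, finite-gap, and steplike backgrounds (Theorem~\ref{thm:main} and
Corollary~\ref{cor:step}). The phase $\Phi_1$ can be kept if $\int_X^{2X}V^2=o(1/\log X)$
(Theorem~\ref{thm:log}, an analogue of the result of \cite{dy}), and by our example $o$ cannot
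be replaced by $O$.

The method has a parallel in the steplike scattering theory of Egorova, Michor, and Teschl \cite{emt}.
There two different half-axis problems are joined through the Wronskian of their Jost
solutions. This Wronskian is holomorphic off the spectrum, its size is controlled by
conservation of flux, and spectral integrals are recovered as jumps across the spectrum.
We join the background to the perturbed operator in a similar way, but at a junction which moves
with the group velocity. No theorem of \cite{emt} applies at our rate of decay, and all
estimates are proved below. The almost monotone quantity in Lemma~\ref{lem:data} is a relative
of the entropy function of Bessonov and Denisov \cite{bd}. Logarithmic divergences caused by
chirped potentials go back to Muscalu, Tao, and Thiele \cite{mtt}, and a divergence of this kind
is also behind \cite{dnc}. For the cubic nonlinear Schr\"odinger equation with $L^2$ data, Chen
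\cite{chen} has found a similar failure of the standard phase together with a generalized one.

The paper is arranged as follows. Section~\ref{secB} describes the backgrounds and their wave
packets. In Section~\ref{secSD} we introduce the scattering data of the junction and find their
asymptotics. The wave operators are constructed in Section~\ref{secW}. Section~\ref{secWKB}
compares our phase with $\Phi_1$ and contains the counterexample.

\section{Periodic and finite-gap backgrounds}\label{secB}

We begin with some standard facts, for which we refer to \cite[Chapter~9]{tes}. Let
$q\in L^\infty(\R_+)$ and $V\in L^2(\R_+)$ be real, and let
\[
H_0=-\frac{d^2}{dx^2}+q,\qquad H=H_0+V
\]
act in $L^2(\R_+)$ with a Dirichlet condition at $0$. Since $V$ is relatively compact, these
operators have the same domain and the same essential spectrum.

Let $\varphi(x,z)$ be the solution of $-f''+(q+V)f=zf$ with $\varphi(0,z)=0$, $\varphi'(0,z)=1$.
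For $z\notin\R$ let $u(x,z)$ be the square integrable (Weyl) solution with $u(0,z)=1$, and
put $M(z)=u'(0,z)$. Then $u-M\varphi$ is entire in $z$, $u(x,\bar z)=\ol{u(x,z)}$, and
\be\label{flux}
\im(\bar uu')(x,z)=\im z\int_x^\infty|u|^2 .
\ee
The functions $M$ and $(u'/u)(x,\cdot)$ map $\C_+$ into itself. If $\mu$ is the measure with
\[
\im M(\la+\I y)=\int\frac{y\,d\mu(E)}{(E-\la)^2+y^2},
\]
then $(\F f)(E)=\int f(x)\varphi(x,E)\,dx$ is unitary from $L^2(\R_+)$ onto $L^2(\mu)$.
At almost every $\la$ the function $M$ has a finite nontangential limit, and
$w(\la)=\pi^{-1}\im M(\la+\I0)$ is the density of $\mu_{ac}$. The corresponding objects
for $H_0$ carry the subscript $0$. We write $W(f,g)=fg'-f'g$ and $\br{s}=1+|s|$.
Scalar products are linear in the first argument.

\begin{hypothesis}\label{hyp}
There is an open set $\Sigma\subset\R$ such that $\sigma_{ess}(H_0)\setminus\Sigma$ has
Lebesgue measure zero and each point of $\Sigma$ is the center of a disc $U$,
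$U\cap\R\subset\Sigma$, on which $-f''+qf=zf$ has a Floquet solution
\[
\psi(x,z)=\E^{\I k(z)x}\chi(x,z),\qquad \psi(0,z)=1.
\]
Here $k$, $\chi$, $\chi'$ are holomorphic in $z$, and $\chi$, $\chi'$ are bounded on
$\R_+\times U$. On $U\cap\R$ the function $k$ is real, $k'>0$, $k''\ne0$, and
$\im\psi'(0,\la)>0$.
\end{hypothesis}

This hypothesis is assumed throughout. For $q=0$ it holds with $\Sigma=(0,\infty)$,
$k=\sqrt z$, $\chi=1$. It holds for periodic $q$ by Floquet theory \cite{eas}, and for
quasi-periodic finite-gap $q$ by the theta function formula for the Baker--Akhiezer function
\cite[Chapter~1]{gh}. In these two cases $\Sigma$ is the interior of the bands with the closed
gaps and the zeros of $k''$ removed. The zeros are isolated, since $k'$ is analytic inside each
component of the essential spectrum and unbounded at its lower end.

Put $\breve\psi(x,z)=\ol{\psi(x,\bar z)}=\E^{-\I kx}\breve\chi(x,z)$,
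$\chi_1=\E^{-\I kx}\psi'$, and $\breve\chi_1=\E^{\I kx}\breve\psi'$. Near the real axis
$u_0=\psi$ for $\im z>0$ and $u_0=\breve\psi$ for $\im z<0$. Hence $\mu_0$ is absolutely
continuous on $\Sigma$, the spectral projection of $\Sigma$ is $P_{ac}(H_0)$, and
\[
W_0(z):=W(\breve\psi,\psi)\quad\text{satisfies}\quad W_0(\la)=2\pi\I\,w_0(\la)\ne0,
\quad\la\in U\cap\R .
\]
In particular $|\chi(x,\la)|$ is bounded below in $x$. Thus $\im k$ is the decay rate of $u_0$,
and the group velocity $v(\la)=1/k'(\la)$ is well defined on $\Sigma$.

All our estimates are local in the energy. We fix compact intervals $I\subset I'\subset U\cap\R$,
with $I$ in the interior of $I'$, and set
\[
\Pi=\{z:\ \re z\in I',\ 0<\im z\le y_0\},\qquad y=\im z,\qquad\gamma=\im k(z).
\]
We take $y_0\le\operatorname{dist}(I,\R\setminus I')$ so small that $\ol\Pi\subset U$ and that
$cy\le\gamma\le Cy$, $|W_0|\ge c$, $|\chi|\ge c$ on $\Pi$. Positive constants $c$, $C$ may depend
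on $I$, $q$, and $V$. By Cauchy's estimate $\chi$, $\breve\chi$, $\chi_1$, $\breve\chi_1$, and $1/W_0$
are Lipschitz functions of $z\in\ol\Pi$, uniformly in $x$.

For large $t$, $\la\in I$, and $\beta\in C_c^\infty(\R)$ we use the notation
\[
\eta=t^{-1/2},\qquad x_\la=v(\la)t,\qquad\beta_\la(E)=\beta\Big(\frac{E-\la}\eta\Big),
\]
and we define the wave packets
\[
\Psi_\beta(\tau)=\E^{-\I\tau H}\F^{-1}\beta_\la,\qquad
\Psi^0_\beta(\tau)=\E^{-\I\tau H_0}\F_0^{-1}\beta_\la .
\]
The size of $V$ near a point $b$, on the scale $1/\eta$, is measured by
\[
\eps_t(b)=\frac1\eta\int_0^\infty\frac{V(x)^2\,dx}{\br{\eta(x-b)}^4}.
\]
By the triangle and Cauchy--Schwarz inequalities,
\be\label{eps}
\eps_t(b')\le\br{\eta(b-b')}^4\eps_t(b),\qquad
\int_0^\infty\frac{|V(x)|\,dx}{\br{\eta(x-b)}^3}\le C\eps_t(b)^{1/2}.
\ee
We also note that $\int_0^x|V|=o(\sqrt x)$, so that
\be\label{L1}
\eta\int_0^{Ct}|V|\to0,\qquad t\to\infty .
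\ee

\begin{lemma}\label{lem:back}
\begin{enumerate}
\item[(i)] For $t/2\le\tau\le2t$ and $x\ge0$,
\be\label{packet}
|\Psi^0_\beta(x,\tau)|+|\partial_x\Psi^0_\beta(x,\tau)|
\le C_\beta\,\eta\,\br{\eta(x-v(\la)\tau)}^{-2}.
\ee
\item[(ii)] There is $K>1$ such that, with $\Delta(t)=t^{-1}+\int_{t/K}^{Kt}V^2$,
\[
\int_I\eps_t(x_\la)\,d\la\le C\Delta(t).
\]
Moreover, there are points $a_t$, $b_t$ with $t/K\le a_t\le x_\la\le b_t\le Kt$ for all $\la\in I$
and $\eps_t(a_t)+\eps_t(b_t)\le C\Delta(t)$. Note that $\Delta(t)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Since $\varphi_0=(\psi-\breve\psi)/W_0$, we have
\[
\Psi^0_\beta(x,\tau)=\frac1{2\pi\I}\int\beta_\la(E)\E^{-\I\tau E}
\big(\psi(x,E)-\breve\psi(x,E)\big)\,dE .
\]
Substitute $E=\la+\eta\sigma$ and write, with $v=v(\la)$,
\[
\E^{-\I\tau E\pm\I k(E)x}=\E^{\I\tau(k(E)v-E)}\,\E^{\I k(E)(\pm x-v\tau)} .
\]
The first factor has bounded derivatives in $\sigma$, because $k'(\la)v=1$ and $\tau\eta^2\le2$.
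Two integrations by parts against the second factor give the bound
$C\eta\br{\eta(\pm x-v\tau)}^{-2}$, which implies \eqref{packet}. For the derivative, replace
$\chi$, $\breve\chi$ by $\chi_1$, $\breve\chi_1$.

(ii). Let $c_1=\frac12\min_Iv$ and $c_2=2\max_Iv$. The integral of $\br{\eta(x-b)}^{-4}$ over
$b\in[c_1t,c_2t]$ is at most $C/\eta$ for all $x$, and at most $C\eta^{-1}(\eta t)^{-3}$ for
$x\notin[c_1t/2,2c_2t]$. As $\eta^2t=1$, the mean value of $\eps_t$ over $[c_1t,c_2t]$ is at most
$C\Delta(t)$ if $K$ is large. This yields $a_t$ and $b_t$. It also yields the first claim,
since $|v'|\ge c$ on $I$.
\end{proof}

\section{Scattering data at a moving junction}\label{secSD}

Consider the potential which equals $q$ to the left of a point $x$ and $q+V$ to the right of it.
Its Weyl solution is $u$ on the right and a combination of $\psi$ and $\breve\psi$ on the left.
Accordingly, for $z\in\Pi$ we define $A=A(x,z)$ and $R=R(x,z)$ by the scattering relations
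\be\label{rel}
u(x,z)=A\E^{\I kx}(\chi+R\breve\chi),\qquad u'(x,z)=A\E^{\I kx}(\chi_1+R\breve\chi_1),
\ee
that is,
\be\label{AR}
A=\frac{W(\breve\psi,u)(x)}{W_0},\qquad
R=\E^{-2\I kx}\frac{W(u,\psi)(x)}{W(\breve\psi,u)(x)} .
\ee
Up to normalization, $1/A$ and $R$ are the transmission and reflection coefficients of the
junction. We also set
\[
\Gamma(x,z)=\frac1{W_0}\int_0^xV\chi\breve\chi,\qquad
\La(a,b;z)=\frac1{W_0}\int_a^bV\breve\chi^2R .
\]
For real $\la\in I'$ we have
\be\label{Gamma}
\re\Gamma(x,\la)=0,\qquad|\Gamma(x,z)-\Gamma(x,\la)|\le C|z-\la|\int_0^x|V| .
\ee

\begin{lemma}\label{lem:data}
If $y_0$ is small enough, the scattering data have the following properties for $z\in\Pi$.

{\bf I}. $A\ne0$, $|R|\le2$, and $\frac13\le|A(0,z)|\le C(1+|M(z)|)$. In particular $A$, $R$,
and $\La$ are holomorphic in $z$.

{\bf II}. We have
\begin{gather}
A(x,z)=A(0,z)\exp\big(\Gamma(x,z)+\La(0,x;z)\big),\label{Aeq}\\
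R'=-2\I kR-W_0^{-1}V(\chi+R\breve\chi)^2,\label{Req}\\
|R(x,z)|\le\E^{-2\gamma(b-x)}|R(b,z)|+C\int_x^b\E^{-2\gamma(s-x)}|V(s)|\,ds,
\qquad x\le b.\label{Rest}
\end{gather}

{\bf III}. There is $C_1>0$ with $C_1y_0\le\frac12$ such that
$\rho(x,z)=1+C_1y-(1-C_1y)|R(x,z)|^2$ satisfies
\begin{gather}
\rho\ge y,\qquad\im(\bar uu')\le C\E^{-2\gamma x}|A|^2\rho,\label{rho}\\
2\re\La(a,b;z)+\log\frac{\rho(b,z)}{\rho(a,z)}\le C\int_a^bV^2,\qquad a\le b.\label{mono}
\end{gather}
\end{lemma}

\begin{proof}
{\bf I}. Write $(u,u')=P(\chi,\chi_1)+Q(\breve\chi,\breve\chi_1)$. At a real energy $\la$ we have
$\breve\chi=\bar\chi$, $\breve\chi_1=\bar\chi_1$, and the Hermitian form $\im(\bar uu')$ in
$(P,Q)$ equals $\pi w_0(\la)(|P|^2-|Q|^2)$. At $z=\la+\I y$ its coefficients change by $O(y)$.
Thus by \eqref{flux}, for large $C_1$,
\[
0<\frac{\im(\bar uu')}{\pi w_0(\la)}\le|P|^2-|Q|^2+(C_1-1)y(|P|^2+|Q|^2).
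\]
Decrease $y_0$ so that $C_1y_0\le\frac12$. Then $P\neq0$ and $|Q|\le2|P|$. Since
$P=A\E^{\I kx}$ and $R=Q/P$, we obtain $A\ne0$, $|R|\le2$, and also \eqref{rho}. The bounds on
$A(0,z)$ follow from $1=A(0,z)(1+R(0,z))$ and \eqref{AR}.

{\bf II}. We have $W(\breve\psi,u)'=V\breve\psi u$ and $W(u,\psi)'=-Vu\psi$. Together with
\eqref{rel} this gives $A'/A=W_0^{-1}V\breve\chi(\chi+R\breve\chi)$, which is \eqref{Aeq}, and
\eqref{Req}. The last term of \eqref{Req} is $O(|V|)$ by {\bf I}, and \eqref{Rest} follows.

{\bf III}. It remains to prove \eqref{mono}. Let $\ell(x)=2\re\La(0,x;z)+\log\rho(x,z)$.
By \eqref{Req},
\[
\rho\,\ell'=-4\gamma(1-C_1y)|R|^2
+2V\re\frac{\rho\breve\chi^2R+(1-C_1y)\bar R(\chi+R\breve\chi)^2}{W_0}.
\]
Keep the number $R$ fixed and put $y=0$ everywhere else in the fraction. The numerator becomes
\[
(1-|R|^2)\bar\chi^2R+\bar R(\chi+R\bar\chi)^2=\bar\chi^2R+\chi^2\bar R+2|\chi R|^2,
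\]
which is real, while $W_0$ becomes purely imaginary. Every term of the numerator contains a
factor $R$ or $\bar R$, so the real part of the original fraction is $O(y|R|)$. Hence
\[
\rho\,\ell'\le-cy|R|^2+Cy|V||R|\le CyV^2 .
\]
Since $\rho\ge y$, we get $\ell'\le CV^2$.
\end{proof}

We record three consequences. First, letting $b\to\infty$ in \eqref{Rest} and using \eqref{eps},
we find for each $s>0$
\be\label{Rsmall}
|R(x,z)|^2\le C_s\,\eps_t(x),\qquad y\ge s\eta .
\ee
Second, \eqref{Gamma}, \eqref{Aeq}, and \eqref{mono} give, for $a\le b$,
\be\label{upper}
|A(b,z)|^2\rho(b,z)\le|A(a,z)|^2\rho(a,z)\exp\Big(C\int_a^bV^2+Cy\int_0^b|V|\Big).
\ee
Third, let $z$ tend nontangentially to a point $\la\in I$ at which $M$ has a finite limit, and fix
$X$. Then $u$ and $u'$ converge uniformly on $[0,X]$, and $|A|$ is bounded below there by
{\bf I} and \eqref{Aeq}. So $A(X,z)$, $R(X,z)$, and $\La(0,X;z)$ converge. At a real energy
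$\im(\bar uu')$ is constant in $x$, and the proof of {\bf I} shows that
\be\label{unit}
|A(X,z)|^2\rho(X,z)\to\big(|A|^2(1-|R|^2)\big)(X,\la+\I0)=\frac{w(\la)}{w_0(\la)}=:\omega(\la).
\ee

\begin{lemma}\label{lem:La}
There is $\eps_0>0$ with the following property. Let $a\le b$, $\eps_t(b)\le\eps_0$, and put
$d=\eps_t(b)+\int_a^bV^2$. Then, for $z\in\Pi$,
\be\label{Lapos}
\re\La(a,b;z)\le C_2d\quad\text{if }y\ge\eta/2,\qquad
|\La(a,b;z)|\le Cd\quad\text{if }y\ge y_0/4,
\ee
and for $\eta\le y\le y_0$,
\be\label{Laint}
\int_I|\re\La(a,b;\la+\I y)|\,d\la\le Cd,\qquad
\int_I|\La(a,b;\la+\I y)|^{1/2}d\la\le Cd^{1/2}.
\ee
\end{lemma}

\begin{proof}
For small $\eps_0$ and $y\ge\eta/2$, \eqref{Rsmall} gives $|R(b,z)|\le\frac12$. Then
\[
\log\frac{\rho(a,z)}{\rho(b,z)}\le-\log(1-|R(b,z)|^2)\le C\eps_t(b),
\]
and the first bound in \eqref{Lapos} follows from \eqref{mono}. For $y\ge y_0/4$, \eqref{Rest}
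gives $\|R\|_{L^2(a,b)}\le C(|R(b,z)|+\|V\|_{L^2(a,b)})$, which implies the second bound.

In \eqref{Laint} we may now assume $y\le y_0/4$. The function $G=C_2d-\La(a,b;\cdot)$ has
nonnegative real part on the rectangle $I'\times[y,y_0]$. So $\re G$ and
$\re\sqrt G\ge|G/2|^{1/2}$ are nonnegative harmonic functions there. Let $z_*$ be the point at
height $y_0/2$ above the midpoint of $I'$. The harmonic measure of the rectangle at $z_*$ has
density at least $c$ on $I+\I y$, uniformly in $y\le y_0/4$. Since $|G(z_*)|\le Cd$, both estimates
follow.
\end{proof}

\begin{corollary}\label{cor:La}
There is a measurable function $\La_\infty:I\to\C$ such that
$\La(0,X;\la+\I0)\to\La_\infty(\la)$ in measure as $X\to\infty$. If $b=b(t)\to\infty$ does not
depend on $\la$ and $\eps_t(b)\to0$, then also $\La(0,b;\la+\I\eta)\to\La_\infty(\la)$ in measure.
\end{corollary}

\begin{proof}
Convergence in measure is given by the complete metric
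$\operatorname{dist}(f,g)=\int_I\min(1,|f-g|^{1/2})$. By \eqref{Laint} with $a=X$,
\[
\limsup_{t\to\infty}\operatorname{dist}\big(\La(0,b;\cdot+\I\eta),\La(0,X;\cdot+\I0)\big)
\le C\Big(\int_X^\infty V^2\Big)^{1/2}.
\]
The choice $b=b_t$ shows that $\La(0,X;\cdot+\I0)$ is a Cauchy family, and both claims follow.
\end{proof}

Now we place the junction at the point $x_\la$, which does depend on $\la$. The argument of $A$
need not converge any more, but its modulus does.

\begin{theorem}\label{thm:local}
We have $\omega>0$ almost everywhere on $I$. Every sequence $t\to\infty$ has a subsequence along
which, for almost every $\la\in I$, the following holds with $A_t=A(x_\la,\la+\I\eta)$.
\begin{enumerate}
\item[(i)] $\eps_t(x_\la)\to0$ and $|A_t|^2\to\omega(\la)$.
\item[(ii)] For every $L>0$ we have $A(x,\la+\eta\zeta)-A_t\to0$ and $R(x,\la+\eta\zeta)\to0$,
uniformly for $|x-x_\la|\le L/\eta$ and $\zeta$ in compact subsets of $\C_+$.
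\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:back} and Corollary~\ref{cor:La} we can choose the subsequence, and a sequence
$X_j\to\infty$, such that for almost every $\la$
\[
\eps_t(x_\la)\to0,\quad\La(0,b_t;\la+\I\eta)\to\La_\infty(\la),\quad
\La(0,X_j;\la+\I0)\to\La_\infty(\la).
\]
Fix such a $\la$ at which $M$ has a finite nontangential limit. The claim about $R$ follows from
\eqref{eps} and \eqref{Rsmall}. In particular $\rho(x_\la,\la+\eta\zeta)\to1$, and likewise
$\rho(b_t,\la+\I\eta)\to1$.

Put $\omega_*=|A(0,\la+\I0)|^2\E^{2\re\La_\infty(\la)}>0$. By \eqref{Aeq}, \eqref{Gamma},
\eqref{L1}, and \eqref{unit},
\[
\lim_t|A(b_t,\la+\I\eta)|^2=\omega_*=\lim_j|A(X_j,\la+\I0)|^2\ge\omega(\la).
\]
So \eqref{upper} with $(a,b)=(x_\la,b_t)$ gives $\liminf|A_t|^2\ge\omega_*$. Next apply
\eqref{upper} with $(a,b)=(X,x_\la)$, use \eqref{unit}, and let first $t$ and then $X$ tend to
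infinity. For every compact set $Z\subset\C_+$ this gives
\[
\limsup_t\,\sup_{\zeta\in Z}|A(x_\la,\la+\eta\zeta)|^2\le\omega(\la).
\]
Hence $\omega(\la)=\omega_*>0$ and (i) holds. Moreover, the functions
$\zeta\mapsto A(x_\la,\la+\eta\zeta)$ form a normal family, and the modulus of each limit
function attains its maximum at $\zeta=\I$. Every limit function is therefore constant, which
proves (ii) for $x=x_\la$. For the other $x$ use $|A'/A|\le C|V|$ and \eqref{eps}.
\end{proof}

\section{The modified wave operators}\label{secW}

For $\la\in\Sigma$ and $t>0$ we define the phase
\be\label{Phi}
\Phi(\la,t)=\arg\frac{u(x,z)}{u_0(x,z)}=\im\int_0^x\Big(\frac{u'}u-\frac{u_0'}{u_0}\Big),
\qquad x=v(\la)t,\quad z=\la+\frac{\I}{\sqrt t}.
\ee

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp} and let $V\in L^2(\R_+)$ be real. Then
\[
\Omega(t)=\E^{\I tH}\E^{-\I tH_0+\I\Phi(H_0,t)}P_{ac}(H_0)
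\]
converges strongly as $t\to+\infty$. The limit $\Omega$ maps the absolutely continuous subspace
of $H_0$ unitarily onto that of $H$ and intertwines the two operators. It is given by
\be\label{Omega}
\F\Omega\F_0^{-1}h=(w_0/w)^{1/2}h\in L^2(\mu_{ac}),\qquad h\in L^2(\Sigma,\mu_0).
\ee
\end{theorem}

The statement for $t\to-\infty$, with $\Phi(\la,-t)=-\Phi(\la,t)$, follows by complex conjugation.
We prepare the proof with two lemmas. In both, $t$ runs through a subsequence from
Theorem~\ref{thm:local}. The point $\la\in I$ is fixed such that the conclusions of that theorem
hold and $M(\la+\I0)\in\C_+$, and constants may depend on $\la$. Note that
\be\label{mu}
\mu([\la-s,\la+s])\le2s\im M(\la+\I s)\le Cs
\ee
for bounded $s>0$. For $\beta\in C_c^\infty(\R)$ we compare the two wave packets by means of
\[
D(\tau)=\Psi_\beta(\tau)-A_t\Psi^0_\beta(\tau).
\]
By \eqref{mu}, $\|\Psi_\beta(\tau)\|+\|D(\tau)\|\le C\eta^{1/2}$.

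\begin{lemma}\label{lem:jump}
For every $L>0$ we have $|D(x_\la,\tau)|+|\partial_xD(x_\la,\tau)|=o(\eta)$, uniformly for
$|\tau-t|\le L/\eta$.
\end{lemma}

\begin{proof}
Let $\operatorname{supp}\beta\subset(-S,S)$ and $Z=\{\zeta:\ |\re\zeta|\le S,\ 0<|\im\zeta|\le1\}$. Put
\[
f(\zeta)=\E^{-\I k(z)x_\la}\big(u(x_\la,z)-A_tu_0(x_\la,z)\big),\qquad z=\la+\eta\zeta,\quad\zeta\in Z.
\]
We claim that
\be\label{fsmall}
\sup_Z|\im\zeta|^2|f(\zeta)|\to0 .
\ee
Let $\im\zeta>0$. If $F:\C_+\to\C_+$ is holomorphic and $F(\la+\I\eta)$ lies in a fixed compact
subset of $\C_+$, then the Schwarz--Pick lemma gives
\[
|F(z)|\le\frac{1+|F(z)|^2}{\im F(z)}\le\frac C{\im\zeta}.
\]
This applies to $F=M$. It also applies to $F=(u'/u)(x_\la,\cdot)$, since
$F(\la+\I\eta)=(\chi_1/\chi)(x_\la,\la)+o(1)$ by \eqref{rel} and Theorem~\ref{thm:local}.
Using \eqref{rho}, \eqref{upper} with $a=0$, and property {\bf I}, we obtain at $x=x_\la$
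\[
|u|^2+|u'|^2\le\frac{C\im(\bar uu')}{\im\zeta}
\le C\E^{-2\gamma x_\la}\frac{1+|M(z)|^2}{\im\zeta}\le\frac{C\E^{-2\gamma x_\la}}{(\im\zeta)^3}.
\]
Since $u_0=\E^{\I kx}\chi$, and since $u$, $u_0$, $k$ take conjugate values at $\bar z$, it follows that
\[
|f(\zeta)|\le C(\im\zeta)^{-3/2},\qquad|f(\bar\zeta)|\le C\E^{-2\gamma x_\la}(\im\zeta)^{-3/2}.
\]
On compact subsets of $Z$ we have $f\to0$ uniformly. In the upper half plane this is
Theorem~\ref{thm:local}~(ii), and in the lower one it follows from
$\gamma x_\la\ge c\sqrt t\im\zeta$. This proves \eqref{fsmall}.

Now put $\tilde\beta(\sigma)=\beta(\sigma)\E^{\I(k(E)x_\la-\tau E)}$ with $E=\la+\eta\sigma$. As in
Lemma~\ref{lem:back}, $\|\tilde\beta\|_{C^3}\le C_L$. Let
$J(s)=\int\tilde\beta(\sigma)f(\sigma+\I s)\,d\sigma$ for $0<|s|\le1$. Since $u-M\varphi$ and
$u_0-M_0\varphi_0$ are entire, the Stieltjes inversion formula expresses $D$ as a jump:
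\[
D(x_\la,\tau)=\frac\eta{2\pi\I}\lim_{s\downarrow0}\big(J(s)-J(-s)\big).
\]
By the Cauchy--Riemann equations and \eqref{fsmall},
\[
|J^{(j)}(s)|=\Big|\int\tilde\beta^{(j)}(\sigma)f(\sigma+\I s)\,d\sigma\Big|\le o(1)\,s^{-2},
\qquad0\le j\le3 .
\]
Apply Taylor's formula of order two at the points $\pm1$, with the remainder in integral form.
Since $\int_s^1(r-s)^2r^{-2}dr\le1$, we get $\sup_s|J(s)|\to0$. The proof for $\partial_xD$ is the
same, with $u'$, $u_0'$ in place of $u$, $u_0$.
\end{proof}

\begin{lemma}\label{lem:cross}
For every $\theta\in C_c^\infty(\R)$ we have $\br{D(t),\Psi^0_\theta(t)}=o(\eta)$.
\end{lemma}

\begin{proof}
Fix $L>1$ and let $t_\pm=t\pm L/\eta$. For $a\in\{0,x_\la\}$ put
$N_a(\tau)=\int_a^\infty D(\tau)\ol{\Psi^0_\theta(\tau)}\,dx$. Since
$\I\partial_\tau D=H_0D+V\Psi_\beta$, integration by parts gives
\[
\I N_a'(\tau)=W\big(\ol{\Psi^0_\theta},D\big)(a)+\int_a^\infty V\Psi_\beta\ol{\Psi^0_\theta}\,dx .
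\]
Let $t_-\le\tau\le t_+$. The Wronskian vanishes for $a=0$. For $a=x_\la$ it is $o(\eta^2)$ by
Lemma~\ref{lem:jump} and \eqref{packet}. The integral is also $o(\eta^2)$, because
\eqref{packet} and \eqref{eps} give
\be\label{VPsi}
\|V\Psi^0_\theta(\tau)\|^2\le C_L\eta^3\eps_t(x_\la).
\ee
Thus $N_0$ and $N_{x_\la}$ vary by $o(\eta)$ on $[t_-,t_+]$.

During this time the packet $\Psi^0_\theta$ crosses the junction. By \eqref{packet}, the norms of
$\Psi^0_\theta(t_+)$ on $(0,x_\la)$ and of $\Psi^0_\theta(t_-)$ on $(x_\la,\infty)$ are at most
$C\eta^{1/2}/L$, with $C$ independent of $L$. Hence
\[
|N_0(t)|\le|N_0(t_+)-N_{x_\la}(t_+)|+|N_{x_\la}(t_-)|+o(\eta)\le C\eta/L+o(\eta).
\]
Since $L$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:local}, $w>0$ almost everywhere on $\Sigma$. Moreover,
$\mu_{ac}(\R\setminus\Sigma)=0$, because $\sigma_{ess}(H)=\sigma_{ess}(H_0)$. So \eqref{Omega}
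defines a unitary intertwining map $\Omega$ between the absolutely continuous subspaces.
Since $\|\Omega(t)f\|=\|\Omega f\|$, it suffices to prove weak convergence. By density and a
partition of unity, we only need to show
\be\label{weak}
\br{\Omega(t)\F_0^{-1}h,\F^{-1}g}\to\int_Ih\bar g\,\omega^{1/2}w_0\,d\la
\ee
for $g\in C_c(\R)$ and continuous $h$ supported in the interior of $I$. It is enough to do so along
a subsequence from Theorem~\ref{thm:local}.

If $|\la'-\la|\le\eta$, then $|x_{\la'}-x_\la|\le C/\eta$. Since $u/u_0=A(1+R\breve\chi/\chi)$,
Theorem~\ref{thm:local} gives, for almost every $\la\in I$,
\be\label{slow}
\sup_{|\la'-\la|\le\eta}\Big|\E^{\I\Phi(\la',t)}-\frac{A_t}{|A_t|}\Big|\to0 .
\ee
Take a real $\theta\in C_c^\infty(-1,1)$ with $\int\theta=1$. By \eqref{slow} and bounded
convergence,
\[
h\E^{\I\Phi(\cdot,t)}-\frac1\eta\int h(\la)\E^{\I\Phi(\la,t)}\theta_\la\,d\la\to0
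\quad\text{in }L^2(\mu_0).
\]
The left side of \eqref{weak} therefore equals
\be\label{super}
\int_Ih(\la)\E^{\I\Phi(\la,t)}B_t(\la,g)\,d\la+o(1),\qquad
B_t(\la,g)=\frac1\eta\br{\Psi^0_\theta(t),\E^{-\I tH}\F^{-1}g}.
\ee
By \eqref{VPsi}, which holds uniformly in $\la\in I$, we have
$\|(H-\la-\I\eta)\Psi^0_\theta(t)\|^2\le C\eta^3(1+\eps_t(x_\la))$. Hence, for all $\la\in I$ and
$g\in C_c(\R)$,
\be\label{B}
|B_t(\la,g)|^2\le C(1+\eps_t(x_\la))\int\frac{\eta\,|g(E)|^2\,d\mu(E)}{(E-\la)^2+\eta^2}.
\ee

Fix $\la$ as in the two lemmas. Let $L>1$ and choose $0\le\beta\le1$ with $\beta=1$ on $[-L,L]$.
We apply \eqref{B} to $g-g(\la)\beta_\la$. The region $|E-\la|\le L\eta$ contributes $o(1)$ to the
integral by continuity of $g$, and the rest contributes at most $C/L$ by \eqref{mu}. On the other
hand, Lemma~\ref{lem:cross} gives
\[
B_t(\la,\beta_\la)=\frac{\ol{A_t}}\eta\br{\Psi^0_\theta(t),\Psi^0_\beta(t)}+o(1)
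=\ol{A_t}\,w_0(\la)+o(1).
\]
Letting $L\to\infty$ and using \eqref{slow} and $|A_t|^2\to\omega(\la)$, we conclude that
\[
\E^{\I\Phi(\la,t)}B_t(\la,g)\to\ol{g(\la)}\,\omega(\la)^{1/2}w_0(\la)
\quad\text{for almost every }\la\in I.
\]
Finally, $\int_I\im M(\la+\I\eta)\,d\la\le C$. So \eqref{B} and Lemma~\ref{lem:back}~(ii) imply
$\int_Y|B_t(\la,g)|\,d\la\le C(|Y|+\Delta(t))^{1/2}$ for every measurable $Y\subset I$.
By Egorov's theorem we can pass to the limit in \eqref{super}, which proves \eqref{weak}.
\end{proof}

\begin{remark}
The theorem has a consequence in which no phase appears. For every absolutely continuous state $f$
of $H$, the density $|\F_0\E^{-\I tH}f|^2w_0$ converges to $|\F f|^2w$ in $L^1(\Sigma)$. For $q=0$
this is convergence of the distribution of the kinetic energy in total variation.
\end{remark}

\begin{corollary}\label{cor:step}
Let $H=-d^2/dx^2+q+V$ in $L^2(\R)$, where $V\in L^2(\R)$ is real and $q$ coincides on $\R_\pm$ with
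bounded periodic or finite-gap potentials $q_\pm$. Let $H_0=H_0^-\oplus H_0^+$ be the background
operator with a Dirichlet condition at $0$, and let $\Phi_\pm$ be the phases \eqref{Phi} of the two
half-axes (after the reflection $x\mapsto-x$ on the left). Then
\[
\E^{\I tH}\E^{-\I tH_0}\big(\E^{\I\Phi_-(H_0^-,t)}\oplus\E^{\I\Phi_+(H_0^+,t)}\big)P_{ac}(H_0)
\]
converges strongly as $t\to+\infty$, and the range of the limit is the absolutely continuous
subspace of $H$.
\end{corollary}

\begin{proof}
A Dirichlet condition at $0$ changes the resolvent of $H$ by an operator of rank one. By the
Kuroda--Birman theorem \cite[Theorem~XI.9]{rs}, wave operators exist and are complete when the
resolvent difference is trace class. Now apply Theorem~\ref{thm:main} on each half-axis and use
the chain rule.
\end{proof}

\section{The WKB phase}\label{secWKB}

On a general background the WKB phase is
\[
\Phi_1(\la,t)=-\I\Gamma(x_\la,\la)=-\frac1{2\pi w_0(\la)}\int_0^{v(\la)t}V(x)|\psi(x,\la)|^2dx .
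\]
For $q=0$ this is the phase in \eqref{CK}. We write
\be\label{Om1}
\Omega_1(t)=\E^{\I tH}\E^{-\I tH_0+\I\Phi_1(H_0,t)}P_{ac}(H_0)
=\Omega(t)\,\E^{\I(\Phi_1-\Phi)(H_0,t)}.
\ee
By Theorem~\ref{thm:main}, the convergence of $\Omega_1(t)$ is now a question about the
stationary equation.

\begin{lemma}\label{lem:diff}
There is a measurable real function $\vartheta$ on $I$ with the following property. If
$a=a(t)\to\infty$, $a\le\min_Ix_\la$, and $\eps_t(a)\to0$, then
\[
\E^{\I(\Phi-\Phi_1)(\la,t)}-\exp\big(\I\vartheta(\la)+\I\im\La(a,x_\la;\la+\I\eta)\big)\to0
\quad\text{in measure on }I.
\]
\end{lemma}

\begin{proof}
By \eqref{slow}, $\E^{\I\Phi(\la,t)}-A_t/|A_t|\to0$ in measure. Insert \eqref{Aeq} and split
$\La(0,x_\la)$ into $\La(0,a)+\La(a,x_\la)$. By \eqref{Gamma} and \eqref{L1},
$\Gamma(x_\la,\la+\I\eta)=\I\Phi_1(\la,t)+o(1)$. Corollary~\ref{cor:La} now gives the claim with
$\vartheta=\arg A(0,\cdot+\I0)+\im\La_\infty$.
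\end{proof}

\begin{theorem}\label{thm:log}
Assume Hypothesis~\ref{hyp}, and let the real function $V\in L^2(\R_+)$ satisfy
\be\label{log}
\int_X^{2X}V^2=o\Big(\frac1{\log X}\Big),\qquad X\to\infty.
\ee
Then $\Omega_1(t)$ converges strongly as $t\to+\infty$, and the limit is complete.
\end{theorem}

\begin{proof}
By \eqref{log}, $\Delta(t)\log t\to0$. Let $Y_t=\{\la\in I:\ \eps_t(x_\la)\le\eps_0\}$, so that
$|I\setminus Y_t|\to0$. Fix $\la\in Y_t$ and put $d_\la=\Delta(t)+\eps_t(x_\la)$. By \eqref{Lapos},
the function $G(z)=C_2d_\la-\La(a_t,x_\la;z)$ has nonnegative real part for $z\in\Pi$,
$y\ge\eta/2$. Applying \eqref{Lapos} also to $\La(x_\la,b_t;z)$, we find in the same region
\[
\re G(z)\le Cd_\la+|\re\La(a_t,b_t;z)| .
\]
For $\eta\le y\le y_0/2$ the disc of radius $y/2$ around $\la+\I y$ lies in this region, so
$|G'(\la+\I y)|\le4y^{-1}\re G(\la+\I y)$. We integrate from $y_0/2$ down to $\eta$ and use the
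second bound in \eqref{Lapos}:
\[
|\La(a_t,x_\la;\la+\I\eta)|\le Cd_\la\log t+4\int_\eta^{y_0/2}|\re\La(a_t,b_t;\la+\I y)|\frac{dy}y .
\]
By Lemma~\ref{lem:back}~(ii) and \eqref{Laint}, the integral of the right side over $Y_t$ is at
most $C\Delta(t)\log t$. Thus Lemma~\ref{lem:diff} gives
$\E^{\I(\Phi_1-\Phi)}\to\E^{-\I\vartheta}$ in measure on each $I$. The last factor in \eqref{Om1}
therefore converges strongly to a unitary operator on the absolutely continuous subspace of $H_0$,
and Theorem~\ref{thm:main} finishes the proof.
\end{proof}

It remains to show that $o$ cannot be replaced by $O$ in \eqref{log}. Let $q=0$. A wave with
momentum $k$ is reflected by oscillations of the potential of frequency $2k$. The chirp
$\cos(x^2/2t)$ has this frequency at $x=2kt$, so all momenta reach their resonance at the same
time $t$. On the way they collect a logarithmically large phase.

Fix a real $\kappa\in C_c^\infty(\frac12,4)$ with $\kappa=1$ on $[1,2]$. Let $\nu_n\in[2^{-n},2^n]$
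be a sequence which takes each value $2^j$, $j\in\Z$, infinitely often. Put $X_n=100^{n^2}$,
$t_n=X_n/\nu_n$, and
\be\label{V}
V(x)=\sum_{n=1}^\infty\frac{2\kappa(x/X_n)}{\sqrt{X_n\log X_n}}\cos\frac{x^2}{2t_n}.
\ee

\begin{theorem}\label{thm:counter}
The potential \eqref{V} is smooth, lies in $L^2(\R_+)$, satisfies $V(x)=O((x\log x)^{-1/2})$, and
has a convergent improper integral. For $q=0$ and every $f\ne0$ in $L^2(\R_+)$, neither
$\Omega_1(t)f$ nor $\E^{\I tH}\E^{-\I tH_0}f$ has a weak limit as $t\to+\infty$.
\end{theorem}

\begin{proof}
The terms of \eqref{V} have disjoint supports and $\sum1/\log X_n<\infty$. An integration by parts
bounds the integral of the $n$-th term over any interval by $C\nu_n^{-1}X_n^{-1/2}$. This gives the
stated properties of $V$.

Given $f\ne0$, choose $\nu=2^j$ and a compact interval $I\subset(\nu^2/4,\nu^2)$ on which $\F_0f$
does not vanish almost everywhere. We let $n\to\infty$ through the indices with $\nu_n=\nu$ and
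write $X=X_n$, $t=t_n$, $\delta=(\log X)^{-1/2}$. For $\la\in I$ we have
$x_\la=2\sqrt\la\,t\in[X,2X]$. We claim that
\be\label{claim}
\La(X/4,x_\la;\la+\I\eta)=\frac1{2\I k}\int_{X/2}^{x_\la}VR\,dx\to-\frac\I{8\nu\la},
\qquad k=\sqrt{\la+\I\eta}.
\ee

We first approximate $R$ on $[X/2,4X]$. There $V=m\,(\E^{\I\Theta}+\E^{-\I\Theta})$ with
$m(x)=\delta X^{-1/2}\kappa(x/X)$ and $\Theta=x^2/2t$, so $|V|\le C\delta\eta$. Put
\[
\xi=\eta(x-x_\la),\qquad d_\pm=2k\pm\frac xt,\qquad
R_0=\frac m{2k}\Big(\frac{\E^{\I\Theta}}{d_+}+\frac{\E^{-\I\Theta}}{d_-}\Big).
\]
Then $|\xi|\le C\sqrt t$ and $d_-=-\eta\xi+\I\eta\la^{-1/2}+O(\eta^2)$. Hence $|d_-|$ is comparable
to $\eta\br\xi$, while $|d_+|$ is comparable to $1$. It follows that
\[
|R_0|\le\frac{C\delta}{\br\xi},\qquad
R_0'=-2\I kR_0-\frac V{2\I k}+O\Big(\frac{\delta\eta}{\br\xi^2}\Big).
\]
Since $\chi=\breve\chi=1$ and $W_0=2\I k$, comparison with \eqref{Req} gives
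\[
(R-R_0)'=-2\I k(R-R_0)+O\big(\delta\eta(|R|+\br\xi^{-2})\big).
\]
At $x=4X$ we have $R_0=0$, and $R=O(t^{-10})$ by \eqref{Rest}, since $V=0$ on $[4X,16X]$.
Let $N$ be the maximum of $\br\xi|R|$ on $[X/2,4X]$. Integrating from the right end and using
$\im k\ge c\eta$, we find
\[
|R-R_0|\le Ct^{-10}+C\delta\int_\xi^\infty\E^{-c(s-\xi)}\Big(\frac N{\br s}+\frac1{\br s^2}\Big)ds
\le C\delta\Big(\frac N{\br\xi}+\frac1{\br\xi^2}\Big).
\]
Thus $N\le C\delta+C\delta N$, and so $N\le C\delta$ for large $n$. Consequently,
\[
\int_{X/2}^{4X}|V||R-R_0|\,dx\le C(\delta^3\log t+\delta^2)\to0 .
\]

Next,
\[
\int_{X/2}^{x_\la}VR_0\,dx=\frac1{2k}\int_{X/2}^{x_\la}m^2
\Big(\frac{1+\E^{2\I\Theta}}{d_+}+\frac{\E^{-2\I\Theta}}{d_-}+\frac1{d_-}\Big)dx .
\]
The first term contributes $O(\delta^2)$. The second contributes $O(\delta^2\eta)$ after an
integration by parts, because $\Theta'$ is comparable to $1$. In the third term we use
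$|\kappa(x/X)^2-1|\le C|x-x_\la|/t\le C|d_-|$ and obtain
\[
\int_{X/2}^{x_\la}\frac{m^2}{d_-}\,dx=\frac{\delta^2t}X\Big(\log\frac1\eta+O(1)\Big)\to\frac1{2\nu}.
\]
This proves \eqref{claim}.

Now we apply Lemma~\ref{lem:diff} twice: at the times $t_n$ with $a=X_n/4$, and at the times $8t_n$
with $a=8X_n$. In both cases $V$ vanishes on $[a/2,3a/2]$, so $\eps_t(a)\to0$. In the second case
$x_\la\in[8X_n,16X_n]$, and hence $\La(a,x_\la;\cdot)=0$. Therefore, in measure on $I$,
\be\label{two}
\E^{\I(\Phi_1-\Phi)(\la,t_n)}\to\E^{-\I\vartheta(\la)}\E^{\I/(8\nu\la)},\qquad
\E^{\I(\Phi_1-\Phi)(\la,8t_n)}\to\E^{-\I\vartheta(\la)} .
\ee
These limits differ almost everywhere. The operators $\Omega(t)$ are unitary for $q=0$, so
Theorem~\ref{thm:main} and \eqref{Om1} give
\[
\br{\Omega_1(t)f,\Omega g}=\br{\E^{\I(\Phi_1-\Phi)(H_0,t)}f,g}+o(1),\qquad g\in L^2(\R_+).
\]
For a suitable $g$ with $\F_0g$ supported in $I$, the right side has two different limit points by
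\eqref{two}. Hence $\Omega_1(t)f$ has no weak limit. Finally, since $\int_0^xV$ converges,
$\E^{-\I\Phi_1(H_0,t)}f$ converges in norm to some $f_1\ne0$. So
$\E^{\I tH}\E^{-\I tH_0}f=\Omega_1(t)f_1+o(1)$ has no weak limit either.
\end{proof}

\begin{remark}
No phase which is linear in $V$ gives complete wave operators for all $V\in L^2$. Indeed, suppose
that such a phase $\tilde\Phi$ did so for the potential \eqref{V} and for its negative. Since
$\Omega(t)^*$ converges strongly on the range of $\Omega$, the function
$\E^{\I(\tilde\Phi-\Phi)}$ would converge in measure on $I$ for both signs. In the product of these
two functions $\tilde\Phi$ cancels. But \eqref{claim} holds unchanged for $-V$, so by \eqref{two}
the limits of the product along $t_n$ and $8t_n$ differ by the factor $\E^{\I/(4\nu\la)}$.
\end{remark}

\end{document}
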